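\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tto}{\rightsquigarrow}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[K\"ahler-Ricci flow on log Calabi-Yau pairs]{Long-time behavior of the cusp and conical K\"ahler-Ricci flows on log Calabi-Yau pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We determine the long-time limit of the cusp K\"ahler-Ricci flow on the complement of a simple normal crossing anticanonical divisor. The volume escapes to infinity, and the rescaled potentials converge to a canonical convex function on the cone over the dual complex. For a polarized pair with maximal boundary, the rescaled metrics collapse smoothly, on a set of almost full volume, to an expanding K\"ahler-Ricci soliton whose Legendre dual is K\"ahler-Einstein. We also find the limit of the conical flow as the cone angle tends to zero, on the time scale of its whole lifespan.

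\tableofcontents

\section{Introduction}

Cao \cite{Cao} proved that the K\"ahler-Ricci flow on a compact Calabi-Yau manifold converges to a Ricci-flat metric. On the complement of a divisor $D$ in a compact K\"ahler manifold $X$, there is a natural flow with cusps along $D$. It was studied by Lott-Zhang \cite{LoZ}, and for singular initial metrics by Chau-Li-Shen \cite{CLS}, Li-Shen-Zheng \cite{LSZ} and Di Nezza-Guedj-Lu \cite{DGL}. For smooth $D$, Liu-Zhang \cite{LZ} showed that on bounded time intervals it is the limit of the conical K\"ahler-Ricci flow as the cone angle $2\pi\gamma$ tends to zero. If $K_X+D$ is ample, the normalized cusp flow converges to the complete K\"ahler-Einstein metric \cite{LoZ}.

The borderline case $c_1(K_X+D)=0$ is the setting of Tian's conjecture, which says that conical K\"ahler-Einstein metrics with small angles converge after rescaling to the Tian-Yau metric \cite{TY}. Biquard-Guenancia \cite{BG} proved it for a smooth anticanonical divisor in a Fano manifold. On the parabolic side, Cao's theorem cannot hold literally in this case: the cusp flow has constant finite volume, while the Ricci-flat volume form has infinite mass. Moreover, the conical flow lives for a time of order $1/\gamma$, and a limit on bounded time intervals sees only its beginning. To our knowledge, neither the long-time limit of the cusp flow nor the small angle limit at times of order $1/\gamma$ was known in this generality. We find both.

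Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, and let $\alpha=[\omega]$. Let $D=\sum_{i=1}^ND_i\neq0$ be a simple normal crossing divisor with $c_1(K_X+D)=0$, and put $M=X\setminus D$. We write $dd^c=\sqrt{-1}\partial\bar\partial$ and omit the factor $2\pi$ from Chern classes. Choose defining sections $\sigma_i$ of $D_i$ and Hermitian metrics with curvatures $\theta_i$ such that $x_i=-\log|\sigma_i|^2>0$. Put $|x|=\sum x_i$ and $\theta=\sum\theta_i$. Fix a Ricci-flat volume form $\mu$ on $M$ such that $dV=e^{-|x|}\mu$ is smooth and positive on $X$. For $\gamma\in[0,1)$, the flow
\[
\partial_t\omega_\gamma(t)=-\Ric(\omega_\gamma(t))+(1-\gamma)[D],\qquad \omega_\gamma(0)=\omega+dd^c\varphi_0,
\]
is given by $\omega_\gamma(t)=\omega-\gamma t\theta+dd^c\varphi_\gamma(t)$, where
\begin{equation}\label{flow}
\dot\varphi_\gamma=\log\frac{(\omega-\gamma t\theta+dd^c\varphi_\gamma)^n}{\mu}+\gamma|x|,\qquad \varphi_\gamma(0)=\varphi_0 .
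\end{equation}
We allow any $\varphi_0\in\PSH(X,\omega)$ with $\varphi_0\geq-A\log(2+|x|)$ for some $A\geq1$. This includes bounded potentials and the potentials of the standard cusp metrics. We always take the solution obtained by smoothing $[D]$ and $\varphi_0$, as in \cite{LSZ,LZ} (see Section \ref{sec:est}). It is defined for $\gamma t<\tau$, where
\[
\tau=\sup\{a>0:\ \alpha-a\,c_1(D)\text{ is K\"ahler}\}.
\]
For $\gamma=0$ it is the cusp flow, which we denote by $\omega(t)=\omega+dd^c\varphi(t)$.

Let $k$ be the largest number of components of $D$ through one point. Each connected component $Z$ of a $k$-fold intersection $\bigcap_{i\in I_Z}D_i$ gives an open cone $\R_{>0}^{I_Z}$. The \emph{skeleton} $\Sigma$ is the disjoint union of these cones, which are the top-dimensional faces of the cone over the dual complex. For $y\in\Sigma$ we write $|y|=\sum y_i$. On small disjoint neighborhoods of the strata $Z$, with $D$ removed, define
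\[
\Log_T=T^{-1}(x_i)_{i\in I_Z}\in\Sigma .
\]
Put $M_T(K)=\Log_T^{-1}(K)$ for $K\subset\Sigma$, and $\mu_T=T^{-k}\mu$. As $T\to\infty$, $(\Log_T)_*\mu_T$ converges weakly to a measure $\lambda$, which on each cone is a positive multiple of Lebesgue measure (compare \cite{BJ}).

For functions $u_T$ on $M$ and $g\in C^0(\Sigma)$, we write $u_T\preceq g$ if
\[
\limsup_{T\to\infty}\ \sup_{M_T(K)}(u_T-g\circ\Log_T)\leq0\quad\text{for every compact }K\subset\Sigma.
\]
We write $u_T\tto g$ if, in addition, $\int_{M_T(K)}|u_T-g\circ\Log_T|\,\mu_T\to0$ for every such $K$.

\begin{thm}\label{A}
There is a function $f$ on $\Sigma$, convex on each cone and depending only on $(X,D,\alpha,\mu)$, such that the cusp flow has the following properties as $t\to\infty$.
\begin{enumerate}
\item $\varphi(t)/t+k(\log t-1)\tto f$.
\item The radial derivative $y\cdot\nabla f$ exists and is continuous, and $(\Log_t)_*\omega(t)^n\to e^{f-y\cdot\nabla f}\lambda$ weakly. The limit has total mass $\alpha^n$, so no volume is lost.
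\item The function $f$ has the same finite limit $f(0)$ at the vertex of every cone, and $t^k\omega(t)^n\to e^{f(0)}\mu$ in $L^1_{loc}(M)$.
\end{enumerate}
\end{thm}

The pair has \emph{maximal boundary} if $k=n$. Then each $Z$ is a point, with local coordinates $z_i$ defining the components of $D$. Put $\pi_T(w)=(e^{-Tw_1},\dots,e^{-Tw_n})$ and $y=w+\bar w$, so that $\Log_T\circ\pi_T=y+O(1/T)$.

\begin{thm}\label{B}
Assume that $k=n$ and that $\alpha$ is rational. There is an open set $\Sigma_{reg}\subset\Sigma$ of full measure on which $f$ is smooth and strictly convex, and
\begin{equation}\label{soliton}
(2\pi)^nn!\,\det D^2f\,dy=e^{f-y\cdot\nabla f}\lambda .
\end{equation}
As $t\to\infty$,
\[
t^{-1}\pi_t^*\omega(t)\longrightarrow\omega_\infty=\sqrt{-1}\sum f_{il}(w+\bar w)\,dw_i\wedge d\bar w_l
\]
in $C^\infty_{loc}$ on $\{w+\bar w\in\Sigma_{reg}\}$. The limit is an expanding K\"ahler-Ricci soliton: $\Ric(\omega_\infty)+\omega_\infty=\mathcal L_\xi\omega_\infty$, where $\xi=\sum(w_i\partial_{w_i}+\bar w_i\partial_{\bar w_i})$.
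\end{thm}

Thus, for any $\ve>0$ and all large $t$, all but a fraction $\ve$ of the volume of $(M,\omega(t)/t)$ lies in an $n$-torus bundle with bounded curvature and fibers of diameter $O(1/t)$. This is a parabolic Strominger-Yau-Zaslow picture. By \eqref{soliton}, the Legendre transform $f^*=y\cdot\nabla f-f$ solves the equation $\det D^2f^*=ce^{f^*}$ of Cheng-Yau \cite{CY}. So the dual semi-flat metric is K\"ahler-Einstein with negative scalar curvature. The simplest model is the explicit flow
\[
\frac{2t}{\log^2|z|^2+c^2t^2}\,\frac{\sqrt{-1}\,dz\wedge d\bar z}{|z|^2}
\]
on $\mathbb C^*$, whose universal cover is the nongradient soliton of Topping-Yin \cite{ToY}.

For a smooth divisor, which is the setting of \cite{LZ}, the limit is governed by the volume function on big classes.

\begin{thm}\label{C}
If $D$ is smooth and connected, then for every K\"ahler class $\alpha$ and every $y>0$,
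\[
\vol\big(\alpha+f'(y)c_1(D)\big)=\int_0^ye^{f(r)-rf'(r)}\,d\lambda(r).
\]
In particular, $-f'(0^+)$ is the pseudoeffective threshold of $D$ with respect to $\alpha$.
\end{thm}

These results belong to a statement that is uniform in the cone angle.

\begin{thm}\label{D}
Let $\gamma_j\in[0,1)$, $T_j\to\infty$ and $\gamma_jT_j\to b\in[0,\infty)$. For $s\in J_b=\{s>0:bs<\tau\}$, put
\[
u_j(s)=T_j^{-1}\varphi_{\gamma_j}(T_js)+ks\log T_j .
\]
\begin{enumerate}
\item There is a continuous function $F_b$ on $\Sigma\times J_b$, independent of the sequence and of $\varphi_0$, such that $u_j(s)\tto F_b(\cdot,s)$ for all $s$. Moreover,
\[
F_0(y,s)=sf(y/s)-ks(\log s-1),\qquad F_b(y,s)=b^{-1}F_1(by,bs)+ks\log b\quad(b>0).
\]
\item For $s$ outside a countable set, which is empty if $b=0$,
\[
(\Log_{T_j})_*\,\omega_{\gamma_j}(T_js)^n\to\nu_s:=e^{\partial_sF_b-b|y|}\lambda,\qquad\nu_s(\Sigma)=(\alpha-bs\,c_1(D))^n .
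\]
\item If $D$ is smooth and connected, then for these $s$ and all $y>0$ we have $\nu_s((0,y))=\vol(\alpha-(bs-\partial_yF_b)c_1(D))$, with either one-sided derivative.
\item If $k=n$ and $\alpha$ is rational, there is an open set of full measure in $\Sigma\times J_b$ on which $F_b$ is smooth and
\[
(2\pi)^nn!\,\det D_y^2F_b\,dy=e^{\partial_sF_b-b|y|}\lambda .
\]
Over this set, $T_j^{-1}\pi_{T_j}^*\omega_{\gamma_j}(T_js)\to dd^cF_b(w+\bar w,s)$ in $C^\infty_{loc}$.
\end{enumerate}
\end{thm}

There are two main difficulties. The first is to show that the limit does not depend on a subsequence. In general no self-map of $M$ realizes the dilations of $\Sigma$, so the flow at two distant times cannot be compared by the maximum principle. We use Mabuchi geodesics in place of dilations. The geodesic from $0$ to a potential scales its energy exactly, and by the three lines theorem it respects upper bounds on the skeleton. This gives a comparison principle between different scales, valid in every K\"ahler class. The use of long geodesic segments is inspired by Berman-Boucksom-Jonsson \cite{BBJ}.

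The second difficulty is regularity. As in Y. Li's approach to the metric SYZ conjecture \cite{Li1}, we apply Savin's small perturbation method \cite{Savin}, in the parabolic form due to Wang \cite{Wang}. This requires uniform closeness of potentials, which does not follow from the convergence $\tto$. For degenerations of compact Calabi-Yau manifolds, Li \cite{Li2} obtained such closeness from the valuatively independent bases of Blum-Liu \cite{BL}. We give an analytic argument instead. Near a point where the limit is twice differentiable, its subdifferentials on a ball of radius $r$ have diameter $o(r)$. This leaves room for a degree $m\gg1/r$ at which the weight $e^{-m\varphi}$ is still under control, and then H\"ormander's estimate produces global sections that are locally close to monomials.

Uniform estimates and Gromov-Hausdorff precompactness for flows on degenerating compact Calabi-Yau manifolds were proved by Han \cite{Han}. Blow-down limits on quasi-projective manifolds with cylindrical, bulging or conical ends were studied by Lott-Zhang \cite{LoZ2}. We do not prove global Gromov-Hausdorff convergence, and for $k<n$ our results concern potentials and volume forms.

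Section \ref{sec:pre} contains preliminaries, and Section \ref{sec:comp} contains two comparison principles. We prove uniform estimates on potentials in Section \ref{sec:est}, and existence and uniqueness of the limit in Section \ref{sec:uni}. Section \ref{sec:smooth} treats smooth divisors, and Section \ref{sec:high} treats maximal boundary.

\section{Preliminaries}\label{sec:pre}

Given $T_j\to\infty$, we write $\Log_j$, $M_j(K)$, $\mu_j$ for the objects at scale $T_j$, and we often write $T$ for $T_j$. Put $\Omega_j(R)=\{|x|\leq RT_j\}$. Constants are independent of $j$.

We cover $X$ by finitely many coordinate polydiscs in which $D=\{z_1\cdots z_l=0\}$, $l\leq k$. There, after relabeling, $x_i+\log|z_i|^2$ is smooth for $i\le l$, and $\mu$ is a smooth positive multiple of $|z_1\cdots z_l|^{-2}$ times Lebesgue measure. Hence
\begin{equation}\label{meas}
\mu_j(\Omega_j(R))\leq C_R,\qquad\inf_{K\Subset\Sigma}\ \limsup_j\mu_j\big(\Omega_j(R)\setminus M_j(K)\big)=0 .
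\end{equation}
For bounded positive functions $a_i$, the same coordinates give
\begin{equation}\label{volume}
\Big(\omega+\sum a_i\,dx_i\wedge d^cx_i\Big)^n\geq c\min_{|I|\leq k}\prod_{i\in I}a_i\cdot\mu ,
\end{equation}
where $dx\wedge d^cx=\sqrt{-1}\partial x\wedge\bar\partial x$. Put $\Psi_j=-\sum_i(1+x_i/T_j)^{1/3}$. If $\beta$ is K\"ahler and $\delta>0$ is small, then
\begin{equation}\label{Psi}
\beta+\delta T\,dd^c\Psi_j\geq c\Big(\omega+T^{-1}\sum(1+x_i/T)^{-5/3}dx_i\wedge d^cx_i\Big)\quad\text{on }M.
\end{equation}

For a K\"ahler form $\beta$ and $\psi\in\PSH(X,\beta)$, let $\MA(\psi)$ be the non-pluripolar product $(\beta+dd^c\psi)^n$. On the finite energy class $\mathcal E^1(X,\beta)$, let
\[
E(\psi)=\frac1{n+1}\sum_{l=0}^n\int_X\psi\,(\beta+dd^c\psi)^l\wedge\beta^{n-l}.
\]
We use the following standard facts \cite{GZ,Dar}.
\begin{itemize}
\item For $u,v\in\mathcal E^1$,
\begin{equation}\label{concave}
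\int(v-u)\MA(v)\leq E(v)-E(u)\leq\int(v-u)\MA(u).
\end{equation}
\item $\MA(\max(u,v))=\MA(u)$ on $\{u>v\}$. If $u$ has full mass, the comparison principle $\int_{\{u<v\}}\MA(v)\leq\int_{\{u<v\}}\MA(u)$ holds for all $v\in\PSH(X,\beta)$.
\item Each $\psi\in\mathcal E^1$ is joined to $0$ by a geodesic $(\Phi_r)_{0\leq r\leq1}$, with $\Phi_0=0$ and $\Phi_1=\psi$. The function $\Phi_{\operatorname{Re}\zeta}(z)$ is $\beta$-psh in $(z,\zeta)$, and $E(\Phi_r)=rE(\psi)$. It is a decreasing limit of geodesics that are continuous up to the boundary and whose smooth endpoints decrease to $\psi$.
\item (Skoda) On an $L^1_{loc}$-compact family of psh or $\beta$-psh functions $u$, the integrals of $e^{-cu}$ over a fixed compact set are uniformly bounded for some $c>0$.
\item (Ko{\l}odziej) If $h\geq0$ is in $L^2$ and $\int h\beta^n=\int\beta^n$, then $\MA(u)=h\beta^n$ has a solution whose oscillation is bounded in terms of $\|h\|_{L^2}$.
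\end{itemize}

\begin{lem}\label{compact}
Let $\psi_j\in\PSH(X,C_0\omega)$ with $\sup_X\psi_j/T_j\to g_0\in\R$. Along a subsequence, $\psi_j/T_j\tto g$, where $g$ is convex on each cone and $g_0-C|y|\leq g\leq g_0$.
\end{lem}

\begin{proof}
Take a chart $(z_1,\dots,z_k,z'')$ centered on a stratum $Z$, with $\omega=dd^cp$ and $p$ bounded. The functions
\[
h_j(w,z'')=T^{-1}(\psi_j+C_0p)(e^{-Tw_1},\dots,e^{-Tw_k},z'')
\]
are psh for $\operatorname{Re}w_i>0$, bounded above by $g_0+o(1)$, and periodic in $\operatorname{Im}w_i$ with period $2\pi/T$.

The supremum of $\psi_j+C_0p$ over $\{|z_i|\leq r,\ |z''|\leq1/2\}$ is convex in $\log r$ and is attained where all $|z_i|=r$. For $r=1/2$ and $r=1/4$ it equals $\sup_X\psi_j+O(1)$, by compactness of normalized quasi-psh functions. Hence it is at least $\sup_X\psi_j-C-C|\log r|$ for $r<1/4$. So for each $a>0$, $h_j\geq g_0-Ca-o(1)$ at some point over $y=(a,\dots,a)$. A subsequence therefore converges in $L^1_{loc}$ to a psh function $h$, which is independent of $\operatorname{Im}w$.

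A change of chart multiplies each $z_i$ by a unit. The induced maps in $(w,z'')$ converge smoothly to the identity in $w$ and to the transition maps of $Z$. Thus the limits $h$ glue along $Z$. As $Z$ is compact and connected, $h$ is independent of $z''$. So $h=g(w+\bar w)$ with $g$ convex.

Hartogs' lemma gives $\psi_j/T\preceq g$ and $g(a,\dots,a)\geq g_0-Ca$. By periodicity, the $L^1_{loc}$ convergence gives $\psi_j/T\tto g$. A convex function bounded above on an orthant is nonincreasing in each variable, so $g\geq g_0-C|y|$.
\end{proof}

\begin{defi}
Let $\beta_j$ be K\"ahler forms converging smoothly to a K\"ahler form $\beta$. A sequence $\phi_j\in\PSH(X,\beta_j)\cap C^\infty(M)$ is \emph{tame} if
\[
-CT_j(1+|x|/T_j)^{1/3}\leq\phi_j\leq CT_j.
\]
It is \emph{controlled} if it is tame and $\MA(\phi_j)\leq C_R\mu_j$ on $\Omega_j(R)$ for every $R$.
\end{defi}

\begin{lem}\label{tail}
If $\phi_j$ is tame, then $\phi_j\in\mathcal E^1(X,\beta_j)$, $E(\phi_j)=O(T_j)$, and
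\[
\int_{M\setminus\Omega_j(R)}\big(1+|\phi_j|/T_j\big)\MA(\phi_j)\leq CR^{-1/3}\qquad(R\geq1).
\]
\end{lem}

\begin{proof}
Let $h=\chi(|x|/RT)$, where $\chi$ is a cutoff equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put $v=RTe^{-|x|/RT}$. For a uniform $C_1$, the bounded function $v$ is $C_1\omega$-psh and
\[
\pm dd^ch\leq C(RT)^{-1}(C_1\omega+dd^cv).
\]
Let $S=\sum_{l=0}^{n-1}(\beta_j+dd^c\phi_j)^l\wedge\beta_j^{n-1-l}$. The mass of $(C_1\omega+dd^cv)\wedge S$ on $M$ is bounded by a cohomological constant. So
\[
\Big|\int h\big(\MA(\phi_j)-\beta_j^n\big)\Big|=\Big|\int\phi_j\,dd^ch\wedge S\Big|\leq CR^{-2/3}.
\]
Also $\int(1-h)\beta_j^n\leq C/R$ and $\int_M\MA(\phi_j)\leq\int\beta_j^n$. Hence $\phi_j$ has full mass, and its mass outside $\Omega_j(R)$ is at most $CR^{-2/3}$. Summing over dyadic values of $R$ gives the stated inequality and $\int|\phi_j|\MA(\phi_j)\leq CT$. The bound on $E$ follows from \eqref{concave}.
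\end{proof}

By \eqref{meas} and Lemma \ref{tail}, a controlled sequence satisfies
\begin{equation}\label{tight}
\inf_{K\Subset\Sigma}\ \limsup_j\int_{M\setminus M_j(K)}\big(1+|\phi_j|/T_j\big)\MA(\phi_j)=0 .
\end{equation}

\section{Comparison principles}\label{sec:comp}

In the next two statements, $T_j$ and $T_j'$ are unrelated sequences tending to infinity, and the forms $\beta_j$ and $\beta_j'$ converge to the same K\"ahler form $\beta$. Primes refer to the second sequence.

\begin{lem}\label{scale}
Let $\psi_j\in\mathcal E^1(X,\beta_j)$ satisfy $\psi_j\leq0$, $\psi_j/T_j\preceq g$ and $\liminf E(\psi_j)/T_j\geq e\in\R$. Then there are $\psi_j'\in\mathcal E^1(X,\beta_j')$ with $\psi_j'\leq0$, $\psi_j'/T_j'\preceq g$ and $\liminf E(\psi_j')/T_j'\geq e$.
\end{lem}

\begin{proof}
Passing to a subsequence of the unprimed data, we may assume $\kappa=T_j'/T_j\leq1$. Let $\Phi_r$ be the geodesic from $0$ to $\psi_j$. Then $\Phi_\kappa\leq0$ and $E(\Phi_\kappa)/T_j'=E(\psi_j)/T_j$.

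Let $z\in M_j'(K)$. In a chart centered on the relevant stratum, write $z_i=e^{-\kappa a_i+\sqrt{-1}\vartheta_i}$ for $i\leq k$, and $\beta_j=dd^cp_j$ with $p_j$ uniformly bounded. The holomorphic curve
\[
z(\zeta)=\big((e^{-a_i\zeta+\sqrt{-1}\vartheta_i})_{i\le k},\,z''\big),\qquad0\leq\operatorname{Re}\zeta\leq1,
\]
stays in the chart, and $z(\kappa)=z$. The function $(\Phi_{\operatorname{Re}\zeta}+p_j)(z(\zeta))$ is subharmonic and bounded above. The three lines theorem, applied first to the continuous approximating geodesics, gives
\[
\Phi_\kappa(z)\leq\kappa\sup_{\operatorname{Re}\zeta=1}\psi_j(z(\zeta))+C .
\]
For $\operatorname{Re}\zeta=1$ we have $\Log_jz(\zeta)=\Log_j'z+O(1/T_j')$. Thus $\Phi_\kappa/T_j'\preceq g$.

Choose $\ve_j\to0$ with $(1-\ve_j)\beta_j\leq\beta_j'\leq(1+\ve_j)\beta_j$, and put $\psi_j'=(1-\ve_j)\Phi_\kappa$. Then
\[
0\leq\beta_j'+dd^c\psi_j'\leq\beta_j+dd^c\Phi_\kappa+2\ve_j\beta_j.
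\]
Since $\Phi_\kappa\leq0$, expanding the definition of the energy gives $E(\psi_j')\geq(1+C\ve_j)E(\Phi_\kappa)$.
\end{proof}

\begin{pro}\label{comparison}
Let $\phi_j$ be controlled and $\phi_j'$ tame, with $\phi_j/T_j\tto g$ and $\phi_j'/T_j'\tto g'$. Suppose that
\[
\MA(\phi_j)\leq\rho_j\mu_j,\qquad\MA(\phi_j')\geq\rho_j'\mu_j' .
\]
Suppose also that, over each compact subset of $\Sigma$, the functions $\rho_j,\rho'_j\geq0$ are uniformly bounded and $\rho_j-\rho\circ\Log_j$ and $\rho_j'-\rho'\circ\Log_j'$ tend to zero in measure, where $\rho,\rho'\in C^0(\Sigma)$. Then
\[
\int_\Sigma(g'-g)_+\,\rho'\,d\lambda\leq\int_\Sigma(g'-g)_+\,\rho\,d\lambda .
\]
\end{pro}

\begin{proof}
Subtract $CT_j$ from $\phi_j$ and $CT_j'$ from $\phi_j'$ to make both nonpositive. By Lemma \ref{tail} we may assume $E(\phi_j)/T_j\to e\in\R$. Lemma \ref{scale} gives $\chi_j\leq0$ at scale $T_j'$, with $\chi_j/T_j'\preceq g$ and $\liminf E(\chi_j)/T_j'\geq e$.

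Put $\psi_j'=\max(\chi_j,\phi_j')$, so that $\psi_j'/T_j'\preceq\max(g,g')$. By \eqref{concave} and locality,
\[
E(\psi_j')-E(\chi_j)\geq\int(\phi_j'-\chi_j)_+\MA(\phi_j').
\]
Hence $\liminf E(\psi_j')/T_j'\geq e+I$ for every real number $I\leq\int(g'-g)_+\rho'\,d\lambda$.

Now apply Lemma \ref{scale} in the opposite direction. We obtain $\psi_j\leq0$ at scale $T_j$, with $\psi_j/T_j\preceq\max(g,g')$ and $\liminf E(\psi_j)/T_j\geq e+I$. By \eqref{concave},
\[
E(\psi_j)-E(\phi_j)\leq\int_{M_j(K)}(\psi_j-\phi_j)_+\rho_j\,\mu_j+\int_{M\setminus M_j(K)}|\phi_j|\MA(\phi_j).
\]
Divide by $T_j$, let $j\to\infty$, and use \eqref{tight}. This gives $I\leq\int(g'-g)_+\rho\,d\lambda$.
\end{proof}

The second principle turns an inequality on the skeleton into a uniform one. Its proof follows Ko{\l}odziej's method.

\begin{pro}\label{domination}
Let $\phi_j$ be controlled, with $\beta_j\to\beta$ and $\phi_j/T_j\tto g$. If $v_j\in\PSH(X,\beta)$, $v_j\leq CT_j$ and $v_j/T_j\preceq g$, then $v_j\leq\phi_j+o(T_j)$ uniformly on each $\Omega_j(R)$.
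\end{pro}

\begin{proof}
We may assume $v_j,\phi_j\leq0$. Fix $\delta>0$ with $\beta-\delta\theta\geq0$. By tameness, $3|g|\leq\delta|y|+C_1$ for some $C_1$. For small $\ve>0$, put
\[
\psi_j=(1-3\ve)v_j-\ve\delta|x|-C_1\ve T,\qquad G_a=\{\phi_j<\psi_j-a\ve T\}\quad(a=1,2).
\]
Then $\psi_j/T\preceq g$. By tameness, $G_1\subset\Omega_j(R_\ve)$ for some $R_\ve$. By \eqref{meas}, $\mu_j(G_1)\to0$, and so $\int_{G_1}\MA(\phi_j)\to0$.

For large $j$ and any bounded $\beta$-psh function $u$, we have $\beta_j+dd^c(\psi_j+\ve u)\geq\ve(\beta+dd^cu)$. The comparison principle gives
\begin{equation}\label{cp}
\ve^n\int_G(\beta+dd^cu)^n\leq\int_G\MA(\phi_j),\qquad G=\{\phi_j<\psi_j+\ve u-a\ve T\}.
\end{equation}

Let $K'\subset G_2$ be a compact set of positive volume. Let $V$ be its extremal function, the regularized supremum of the $\beta$-psh functions that are nonpositive on $K'$. It is bounded and nonnegative, it vanishes almost everywhere on $K'$, and $(\beta+dd^cV)^n$ is supported on $K'$. Put $L=\sup V$, and apply \eqref{cp} with $a=1$ and $u=\min(1,T/L)(V-L)$. Since $-T\leq u\leq0$, we have $G_2\subset G\subset G_1$. Therefore
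\[
\ve^n\min(1,T/L)^n\int_X\beta^n\leq\int_{G_1}\MA(\phi_j)\to0 .
\]
So $L\geq L_jT$, where $L_j\to\infty$ is independent of $K'$. Skoda's estimate for $V-L$ gives $\int_{K'}\beta^n\leq Ce^{-cL_jT}$. The same bound then holds for $G_2$.

On $G_2$ we have $\MA(\phi_j)\leq C_\ve e^{R_\ve T}\beta^n$. Hence the density of $\mathbf 1_{G_2}\MA(\phi_j)$ tends to zero in $L^2(\beta^n)$. By Ko{\l}odziej's theorem we can solve
\[
(\beta+dd^cu)^n=2\ve^{-n}\mathbf 1_{G_2}\MA(\phi_j)+c_j\beta^n,\qquad-C\leq u\leq0,
\]
with $c_j\to1$. For this $u$ and $a=2$ we have $G\subset G_2$, and \eqref{cp} forces $G$ to have volume zero. An almost everywhere inequality between quasi-psh functions holds everywhere, so $\phi_j\geq\psi_j-2\ve T-C$. On $\Omega_j(R)$ this gives $\phi_j\geq v_j-\ve(\delta R+C_1+2)T-C$, and $\ve$ is arbitrary.
\end{proof}

\section{Uniform estimates on metric potentials}\label{sec:est}

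Let $\varphi_0^\ve$ be smooth strictly $\omega$-psh functions decreasing to $\varphi_0$ as $\ve\searrow0$, and put $\psi^\ve=(1-\gamma)\sum\log(|\sigma_i|^2+\ve)$. By \cite{TZ}, the equation
\begin{equation}\label{approx}
\dot\varphi^\ve=\log\frac{(\omega-\gamma t\theta+dd^c\varphi^\ve)^n}{dV}+\psi^\ve,\qquad\varphi^\ve(0)=\varphi_0^\ve,
\end{equation}
has a smooth solution for $\gamma t<\tau$. By the maximum principle $\varphi^\ve$ decreases as $\ve\searrow0$, and $\varphi_\gamma$ is defined as its limit. For smooth $D$ and bounded $\varphi_0$, this is the flow of \cite{LZ}; for $\gamma=0$ see Remark 6.4 there.

Changing the Hermitian metrics changes $x_i$ and $\varphi_\gamma(t)$ by uniformly bounded functions, which does not affect our statements. So, given $a<\tau$, we may and do assume that $\omega-a\theta>0$.

\begin{pro}\label{estimates}
The function $\varphi_\gamma$ is smooth on $M$ for $t>0$, solves \eqref{flow} there, and satisfies $\ddot\varphi_\gamma\leq n/t$. For each $a<\tau$ there is a constant $C$, independent of $\gamma$, such that
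\begin{equation}\label{C0}
-Ct\big(1+\log(1+|x|/t)\big)\leq\varphi_\gamma(t)+kt\log t\leq Ct\qquad(t\geq1,\ \gamma t\leq a).
\end{equation}
\end{pro}

\begin{proof}
\emph{Lower bound.} Put $r=\Lambda(1+t)$ and
\[
B=-2(t+A)\sum_i\log(1+x_i/r)-k\int_0^t\log(1+t')\,dt'-C(1+t).
\]
If $\Lambda$ is large, then
\[
\omega-\gamma t\theta+dd^cB\geq c\omega+\sum_i\frac{2(t+A)}{(r+x_i)^2}\,dx_i\wedge d^cx_i .
\]
By \eqref{volume}, the volume form of the left side is at least $c(1+t)^{-k}\prod_i(1+x_i/r)^{-2}\mu$. On the other hand,
\[
\dot B\leq-2\sum\log(1+x_i/r)-k\log(1+t)+2AN-C.
\]
Since $\psi^\ve\geq-|x|$, the function $B$ is a strict subsolution of \eqref{approx} on $M$ when $C$ is large. Also $B(0)\leq\varphi_0$, and $B\to-\infty$ along $D$. Hence $\varphi^\ve\geq B$, which gives the lower bound in \eqref{C0}.

\emph{Interior estimates.} These are standard, and we recall the argument. Let $\omega^\ve$ be the evolving form in \eqref{approx}, and $\Delta$ its Laplacian. Differentiating twice in $t$ gives
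\[
(\partial_t-\Delta)\ddot\varphi^\ve=-|\partial_t\omega^\ve|^2\leq-(\ddot\varphi^\ve)^2/n,
\]
so $\ddot\varphi^\ve\leq n/t$. On a bounded time interval we have $B\leq\varphi^\ve\leq C$. Hence $\dot\varphi^\ve$ is locally bounded on $M$ for $t>0$, and
\[
t\dot\varphi^\ve\leq\varphi^\ve-\varphi_0^\ve+nt\leq C\log(2+|x|).
\]
As $dd^c\psi^\ve\geq-C\omega$, the Aubin-Yau inequality with P\u aun's trick \cite{Paun} gives
\[
(\partial_t-\Delta)(\log\tr_\omega\omega^\ve+\psi^\ve)\leq C\tr_{\omega^\ve}\omega.
\]
Consider $H=t(\log\tr_\omega\omega^\ve+\psi^\ve)-C_1(\varphi^\ve+\delta|x|)$, with $\delta$ small and $C_1$ large. It tends to $-\infty$ along $D$ and is bounded above at $t=0$. We have
\[
\log\tr_\omega\omega^\ve+\psi^\ve\leq(n-1)\log\tr_{\omega^\ve}\omega+\dot\varphi^\ve+C,\qquad-\dot\varphi^\ve\leq n\log\tr_{\omega^\ve}\omega+|x|+C.
\]
At a maximum of $H$ with $t>0$, these inequalities give $\tr_{\omega^\ve}\omega\leq C(1+|x|)$, and then $H\leq C$. So \eqref{approx} is locally uniformly parabolic on $M$ for $t>0$. The Evans-Krylov and Schauder estimates give $\varphi^\ve\to\varphi_\gamma$ in $C^\infty_{loc}$.

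\emph{Upper bound.} We have $\int e^{\dot\varphi^\ve-\psi^\ve}dV=\int(\omega-\gamma t\theta)^n\leq C$. Jensen's inequality in time and Fatou's lemma give
\[
\int_Me^{\varphi_\gamma(t)/t-\gamma|x|}\mu\leq C\qquad(t\geq1).
\]
It remains to show that the same integral, with $\varphi_\gamma(t)$ replaced by $\varphi_\gamma(t)-\sup_X\varphi_\gamma(t)$, is at least $ct^k$. For bounded $t$ this follows from Jensen's inequality and the $L^1$ bound for normalized quasi-psh functions. Along a sequence $t_j\to\infty$ it follows from Lemma \ref{compact}, by integrating over $M_{t_j}(K)$ for a closed ball $K$, where $\gamma|x|$ is bounded.
\end{proof}

\section{Existence and uniqueness of the limit}\label{sec:uni}

Take a sequence as in Theorem \ref{D}, and put $\beta_j(s)=\omega-\gamma_jT_js\theta$. Equation \eqref{flow} becomes
\begin{equation}\label{rescaled}
\big(\beta_j(s)+T_j\,dd^cu_j(s)\big)^n=e^{\partial_su_j-\gamma_j|x|}\mu_j,\qquad\partial_s^2u_j\leq n/s .
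\end{equation}
By \eqref{C0}, $u_j$ is uniformly bounded on $\Omega_j(R)$ for $s$ in compact subsets of $J_b$. By semiconcavity, so is $\partial_su_j$. Thus $T_ju_j(s)$ is controlled for each $s$.

Apply Lemma \ref{compact} at rational times and use the Lipschitz bound in $s$. Along a subsequence we get $u_j(s)\tto F(\cdot,s)$, locally uniformly in $s\in J_b$. The limit $F$ is continuous and convex in $y$, and $F-ns\log s$ is concave in $s$. It is Lipschitz in $s$ on bounded subsets of $\Sigma$, locally in $J_b$. For $S\in J_b$ and $s\leq S$,
\begin{equation}\label{Fbound}
-Cs\big(1+\log(1+|y|/s)\big)\leq F(y,s)+ks\log s\leq Cs .
\end{equation}

\begin{pro}\label{unique}
Let $F$ and $F'$ be two such limits with the same $b$, possibly from different initial potentials. Then $F=F'$.
\end{pro}

\begin{proof}
By symmetry it suffices to prove $F'\leq F$. Fix $S\in J_b$, $\ve\in(0,1)$ and a small $h>0$. As in \cite{GLZ}, we regularize a subsolution by averaging in time. For $s\in[2h,S]$, put
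\[
W_j(s)=\delta(1+s)\Psi_j'-C_1s,\qquad v_j(s)=\frac{1-\ve}{2h}\int_{s-h}^{s+h}u_j'(r)\,dr+\ve W_j(s).
\]
By \eqref{Psi} and \eqref{volume}, we can choose $\delta$ small and $C_1$ large, independent of $h$ and $\ve$, such that
\[
(\beta_j'(s)+T_j'dd^cW_j)^n\geq c\prod_i(1+x_i/T_j')^{-5/3}\mu_j'\geq e^{\partial_sW_j}\mu_j' .
\]
Since $\beta_j'(s)$ is affine in $s$ and $\log\det$ is concave, \eqref{rescaled} gives
\begin{equation}\label{sub}
(\beta_j'(s)+T_j'dd^cv_j)^n\geq e^{\partial_sv_j-\gamma_j'|x|}\mu_j' .
\end{equation}
The sequence $T_j'v_j(s)$ is tame. We have $W_j\tto W$ with $W\leq-\delta|y|^{1/3}$, and
\[
v_j(s)\tto V(\cdot,s)=\frac{1-\ve}{2h}\int_{s-h}^{s+h}F'(\cdot,r)\,dr+\ve W(\cdot,s).
\]
The formula for $\partial_sv_j$ involves only $u_j'(s\pm h)$ and $\Psi_j'$. So $\partial_sv_j$ converges in measure to $\partial_sV$ over compact subsets of $\Sigma$. For the same reason, $\partial_sV$ is Lipschitz in $s$ on bounded subsets of $\Sigma$.

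Put $d(s)=\sup_\Sigma(V-F)(\cdot,s)$. By \eqref{Fbound}, $V-F\to-\infty$ as $|y|\to\infty$, uniformly in $s$. So $d(s)$ is finite, and the sets $\{V-F>d(s)-1\}$ lie in a fixed bounded subset of $\Sigma$. Let $0<\eta<1$ and $s-\eta\geq2h$. Below, constants may depend on $h$ and $\ve$ but not on $s$ or $\eta$. Semiconcavity gives
\[
\partial_su_j(s)\leq\frac{u_j(s)-u_j(s-\eta)}\eta+C\eta .
\]
We apply Proposition \ref{comparison} to $T_ju_j(s)$ and $T_j'(v_j(s)-d(s)+\eta^2)$. By \eqref{rescaled} and \eqref{sub}, we may take
\[
\log\rho=\frac{F(\cdot,s)-F(\cdot,s-\eta)}\eta+C\eta-b|y|,\qquad\log\rho'=\partial_sV(\cdot,s)-b|y| .
\]
The set $\{(V-F)(\cdot,s)>d(s)-\eta^2\}$ is open, bounded and nonempty. So it contains a point $y$ where $\rho'\leq\rho$. At this point,
\[
V(y,s)-V(y,s-\eta)\leq\eta\,\partial_sV(y,s)+C\eta^2\leq F(y,s)-F(y,s-\eta)+C\eta^2 .
\]
Hence $d(s)\leq d(s-\eta)+C\eta^2$. Subdividing $[2h,s]$ into ever smaller intervals, we get $d(s)\leq d(2h)$.

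Finally, \eqref{Fbound} gives, with $C$ now independent of $h$,
\[
d(2h)\leq Ch|\log h|+\sup_y\big(Ch\log(1+|y|/h)-\ve\delta|y|^{1/3}\big).
\]
Since $h\log(1+|y|/h)\leq3h^{2/3}|y|^{1/3}$, we have $\limsup_{h\to0}d(2h)\leq0$. Letting $h\to0$ gives $(1-\ve)F'+\ve W\leq F$ for $s\leq S$. Now let $\ve\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}(1),(2) and of Theorem \ref{A}]
By Proposition \ref{unique}, the whole sequence converges to a limit $F_b$. Replacing $T_j$ by $cT_j$ gives
\[
F_{cb}(y,s)=c^{-1}F_b(cy,cs)+ks\log c .
\]
This proves Theorem \ref{D}(1) and Theorem \ref{A}(1), with $f=F_0(\cdot,1)-k$.

For compact $K$, the function $s\mapsto\int_KF_b\,d\lambda$ is semiconcave. So, outside a countable set of times, $\partial_sF_b(y,s)$ exists for almost every $y$. If $b=0$, the function $sf(y/s)$ is both convex and semiconcave in $s$. Then $\partial_sF_0$ exists everywhere and is continuous, and $\partial_sF_0(y,1)=f-y\cdot\nabla f$.

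Up to errors $C\eta$, the function $\partial_su_j(s)$ lies between the forward and backward difference quotients of step $\eta$. Let $j\to\infty$ and then $\eta\to0$. At the above times, we see that $\partial_su_j$ converges in measure to $\partial_sF_b$ over compact subsets of $\Sigma$. It is also bounded there. Together with \eqref{rescaled} and \eqref{tight}, this proves Theorem \ref{D}(2) and Theorem \ref{A}(2).

Let $\gamma=0$. By Lemma \ref{compact}, $\sup_Xu_j(s)$ converges, and its limit is the limit of $F_0(y,s)$ as $y\to0$ in any cone. This limit equals $sf(0)-ks(\log s-1)$. Also $u_j(s)-\sup_Xu_j(s)\to0$ in $L^1(X)$. The same difference quotients show that $\partial_su_j(1)\to f(0)$, boundedly and in measure on compact subsets of $M$. Since $T_j^k\omega(T_j)^n=e^{\partial_su_j(1)}\mu$, this proves Theorem \ref{A}(3).
\end{proof}

\section{The case of a smooth divisor}\label{sec:smooth}

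We use three facts about contact sets. Let $\beta$ be a smooth closed real $(1,1)$-form, and let $h$ be smooth on $X$.
\begin{enumerate}
\item[(a)] If $v\leq h$ is $\beta$-psh, then $\MA(v)=(\beta+dd^ch)^n$ on $\{v=h\}$ \cite{DT}.
\item[(b)] If $[\beta]$ is big and $v$ is the largest such function, then $\MA(v)$ is carried by $\{v=h\}$ and has mass $\vol([\beta])$ \cite{BEGZ,DT}.
\item[(c)] If $P$ is the largest $\beta$-psh function below two $\beta$-psh functions $u$ and $v$, then $\MA(P)\leq\mathbf 1_{\{P=u\}}\MA(u)+\mathbf 1_{\{P=v\}}\MA(v)$ \cite[Lemma 3.7]{DDL}.
\end{enumerate}
Recall also that $\vol$ is continuous, vanishes on classes that are not big, and bounds the non-pluripolar mass of every positive current in the class \cite{Bou,BEGZ}.

\begin{proof}[Proof of Theorem \ref{D}(3) and of Theorem \ref{C}]
Here $\Sigma=(0,\infty)$ and $x=x_1$. Fix a time $s$ as in Theorem \ref{D}(2). Write $\phi_j=T_ju_j(s)$, $\beta_j=\beta_j(s)\to\beta$, $g=F_b(\cdot,s)$ and $v(p)=\vol([\beta-p\theta])$. Fix $y>0$. We claim that
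\begin{equation}\label{twosided}
v(-g'(y^+))\leq\nu_s((0,y))\leq v(-g'(y^-)).
\end{equation}
Since $g$ is convex and $v$ is nonincreasing, all three terms must then be equal.

For the first inequality, let $p>-g'(y^+)\geq0$, with $[\beta-p\theta]$ big. Let $P_j$ be the largest $(\beta_j-p\theta)$-psh function below $\phi_j+px$. This obstacle is smooth on $M$ and tends to $+\infty$ along $D$. So it can be truncated to a smooth function on $X$ without changing $P_j$ or the contact set. By (a) and (b),
\[
\vol([\beta_j-p\theta])=\int_{\{P_j=\phi_j+px\}}\MA(\phi_j).
\]
The maximum principle on discs transverse to $D$ gives $P_j\leq T(g(y)+py+o(1))$ on $\{x\geq yT\}$. But $g(r)+pr>g(y)+py$ for $r>y$. Since $\phi_j/T\tto g$, the part of the contact set over any compact subset of $(y,\infty)$ has $\mu_j$-measure tending to zero. By \eqref{tight}, $v(p)\leq\nu_s((0,y))$. Now let $p\searrow-g'(y^+)$.

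The second inequality is trivial if $g'(y^-)=0$. Otherwise let $0\leq p<-g'(y^-)$ and $c=g(y)+py$. Let $P_j$ be the largest $\beta_j$-psh function below $\min(0,\phi_j-cT)$. It has full mass because $P_j\geq\phi_j-CT$. By (c),
\begin{equation}\label{roof}
\int_X\beta_j^n\leq\int_{\{P_j=0\}}\beta_j^n+\int_{\{P_j=\phi_j-cT\}}\MA(\phi_j).
\end{equation}
The three circles theorem on transverse discs gives $P_j\leq-(p-o(1))x+C$ on $\{x\leq yT\}$. But $g(r)-c>-pr$ for $r<y$. As before, the last term in \eqref{roof} has upper limit at most $\nu_s((y,\infty))$.

Pass to a subsequence. If $\sup P_j\to-\infty$, the first term on the right of \eqref{roof} eventually vanishes. Otherwise $P_j$ converges in $L^1$ and almost everywhere to a $\beta$-psh function $P\leq\min(0,C-px)$. Then $\beta+dd^cP\geq p[D]$, and (a) gives
\[
\limsup_j\int_{\{P_j=0\}}\beta_j^n\leq\int_{\{P=0\}}\beta^n\leq\int_X\MA(P)\leq v(p).
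\]
Since $\nu_s(\Sigma)=\int\beta^n$, we obtain $\nu_s((0,y))\leq v(p)$. Letting $p\nearrow-g'(y^-)$ proves \eqref{twosided}.

The formula in Theorem \ref{C} is the case $b=0$, $s=1$. Its right side is positive for $y>0$ and tends to zero as $y\to0$, which identifies $-f'(0^+)$.
\end{proof}

\begin{rem}
So far we have not used that $\mu$ is Ricci-flat. Hence Theorems \ref{A}, \ref{C} and \ref{D}(1)--(3) hold on an arbitrary simple normal crossing pair with $D\neq0$, for the flow twisted by a smooth closed form in $-c_1(K_X+D)$.
\end{rem}

\section{High order uniform estimates}\label{sec:high}

From now on $k=n$. We write $\partial g(y)$ for the subdifferential of a convex function.

\begin{lem}\label{integrable}
There is $c_n>0$ with the following property. Let $\psi_j\in\PSH(X,C_0\omega)$ and $\psi_j/T_j\tto g$. If $K\subset\Sigma$ is compact, $m>0$, and $m\operatorname{diam}\partial g(y)<c_n$ for all $y\in K$, then
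\[
\int_{M_j(K)}e^{-m(\psi_j-T_jg\circ\Log_j)}\mu\leq e^{o(T_j)} .
\]
\end{lem}

\begin{proof}
Put $a_i=-\log|z_i|^2$. Consider the psh functions $h\leq1$ on the connected Reinhardt domain $\{|a|<2\}$ whose maximum on the torus $\{a=0\}$ is $0$. They form a relatively compact family in $L^1_{loc}$. By Skoda's theorem we can choose $c_n$ such that $\int_{\{|a|<1\}}e^{-2c_nh}\leq C$ for all of them. Here $|a|$ is the Euclidean norm.

In the chart at a point stratum, write $\omega=dd^cp$. Let $G_j(a)$ be the maximum of $\psi_j+C_0p$ on the torus over $a$. This is a convex function. Since $\psi_j/T\tto g$, the convex functions $G_j(Ty)/T$ converge to $g$ in $L^1_{loc}$, hence locally uniformly.

Let $a^j/T_j\to y\in K$ and $\xi\in\partial g(y)$. For large $j$, all subgradients of $G_j$ on $\{|a-a^j|<2\}$ lie within $c_n/m$ of $\xi$. After a rescaling of the coordinates $z_i$, the function
\[
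h=\frac m{2c_n}\big(\psi_j+C_0p-G_j(a^j)-\xi\cdot(a-a^j)\big)
\]
therefore belongs to the above family. So
\[
\int_{\{|a-a^j|<1\}}e^{-m\psi_j}\mu\leq Ce^{-mG_j(a^j)}=e^{-mTg(y)+o(T)}.
\]
The sequence $a^j$ is arbitrary, so this bound is uniform over $K$. Finally, $O(T^n)$ such domains cover $M_j(K)$.
\end{proof}

The next proposition adapts the peak section method of Tian \cite{Tian}. Let $B_r$ denote the closed ball of radius $r$ about a fixed point $y_0\in\Sigma$.

\begin{pro}\label{peak}
Let $\phi_j$ be controlled, with $\beta_j\to\beta$ and $\phi_j/T_j\tto g$. Let $Q$ be a quadratic polynomial with $\Lambda^{-1}\leq D^2Q\leq\Lambda$, and suppose that $|g-Q|\leq\eta r^2$ on $B_r\subset\Sigma$. Suppose that $m\beta$ is the curvature of a Hermitian holomorphic line bundle $L$, where
\[
\eta^{-1/4}\leq mr\leq2\eta^{-1/4}.
\]
If $\eta\leq\eta_0(n,\Lambda)$, then
\[
\limsup_j\sup_{M_j(B_{r/16})}|\phi_j/T_j-Q\circ\Log_j|\leq C(n,\Lambda)\,\eta^{1/2}r^2 .
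\]
\end{pro}

\begin{proof}
Only the lower bound needs proof. The numbers $m,r,\eta$ stay fixed as $j\to\infty$. Difference quotients of step $\eta^{1/2}r$ show that $\operatorname{diam}\partial g(y)\leq C\eta^{1/2}r$ on $B_{r/2}$. Thus $m\operatorname{diam}\partial g\leq C\eta^{1/4}<c_n$ there.

Choose $\ve_j\to0$ with $\ve_j\geq1/T_j$ and $\|\beta_j-\beta\|_{C^0}=o(\ve_j)$. Put
\[
\psi_j=(1-\ve_j)\phi_j+\ve_j\delta T\Psi_j,\qquad\Theta_j=\beta+dd^c\psi_j .
\]
Then $\psi_j/T\tto g$. By \eqref{Psi}, $\Theta_j$ is a K\"ahler form on $M$ for large $j$. Let $\chi$ be a cutoff supported in $B_{r/2}$ and equal to $1$ on $B_{r/4}$, and put $\chi_j=\chi\circ\Log_j$. Again by \eqref{Psi}, $|\bar\partial\chi_j|^2_{\Theta_j}\leq C_r/(\ve_jT)\leq C_r$.

Fix $y_1\in B_{r/16}$, and choose $q\in\mathbb Z^n$ with $|q/m+\nabla Q(y_1)|\leq\sqrt n/m$. The polynomial $Q+q\cdot y/m$ attains its minimum $a$ within distance $C/m\leq C\eta^{1/4}r$ of $y_1$. For small $\eta$, the function $G=g+q\cdot y/m$ therefore satisfies
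\begin{equation}\label{G}
\begin{gathered}
G\geq a-\eta r^2\ \text{ on }B_r,\qquad G\geq a+cr^2\ \text{ on }B_{r/2}\setminus B_{r/4},\\
G\leq a+C\eta^{1/2}r^2\ \text{ near }y_1,
\end{gathered}
\end{equation}
where $c,C>0$ depend only on $n$ and $\Lambda$.

For an $L$-valued $(n,0)$-form $S$, let $|S|^2$ be the associated volume form, and put $\|S\|^2=\int_M|S|^2e^{-m\psi_j}$. With a fixed local holomorphic frame $e$ of $L$, let
\[
\zeta=z^q\,\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_n}{z_n}\otimes e .
\]
Then $|\zeta|^2=e^{-Tq\cdot\Log_j+O(1)}\mu$. The manifold $M$ carries a complete K\"ahler metric, and the curvature $m\Theta_j$ is positive. So the H\"ormander-Demailly theorem \cite{Dem} gives a solution of $\bar\partial u=\bar\partial\chi_j\wedge\zeta$ on $M$ with
\[
\|u\|^2\leq\int|\bar\partial\chi_j|^2_{m\Theta_j}|\zeta|^2e^{-m\psi_j}.
\]
Put $S=\chi_j\zeta-u$. By Lemma \ref{integrable} and \eqref{G},
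\[
\|u\|^2\leq e^{-mT(a+cr^2)+o(T)},\qquad\|S\|^2\leq e^{-mT(a-\eta r^2)+o(T)} .
\]
The form $S$ is holomorphic on $M$. It is square integrable because $\psi_j$ is bounded above, so it extends across $D$.

Apply the mean value inequality on unit polydiscs in the coordinates $\log z_i$, and use $\psi_j/T\preceq g$. Over any compact subset of any cone of $\Sigma$, we get
\begin{equation}\label{mean}
|S|^2/\mu\leq\|S\|^2e^{mTg\circ\Log_j+o(T)}.
\end{equation}
The same estimate holds for $u$ over $B_{r/8}$, since $u$ is holomorphic over $B_{r/4}$. Over a small neighborhood of $y_1$, \eqref{G} then gives
\begin{equation}\label{monomial}
|u|^2/|\zeta|^2\leq e^{mT(G\circ\Log_j-a-cr^2)+o(T)}\to0 .
\end{equation}
In particular $S\not\equiv0$. Define
\[
v_j=m^{-1}\log\big(|S|^2/\mu\big)+T(a-\eta r^2).
\]
This function is bounded above, and it is $\beta$-psh because $\mu$ is Ricci-flat. By \eqref{mean}, $v_j/T\preceq g$. Lemma \ref{compact}, applied to $v_j-\sup v_j$, then shows that $v_j\leq CT$. By \eqref{monomial} and \eqref{G}, over a neighborhood of $y_1$ we have
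\[
v_j/T\geq-q\cdot\Log_j/m+a-\eta r^2-o(1)\geq g\circ\Log_j-C\eta^{1/2}r^2-o(1).
\]
By Proposition \ref{domination}, $\phi_j/T$ satisfies the same lower bound there. Finitely many such neighborhoods cover $B_{r/16}$.
\end{proof}

We use the following form of Wang's theorem \cite[Theorem 1.1]{Wang}. Let $\mathcal F$ be a monotone function of symmetric matrices, with $\mathcal F(0)=0$, which is smooth and uniformly elliptic near $0$. For each small $\delta>0$ there is $\delta'>0$, depending only on $\delta$, the dimension and $\mathcal F$ near $0$, with this property. Every solution of $\partial_sv=\mathcal F(D^2v)$ on the unit parabolic cylinder with $|v|\leq\delta'$ satisfies $|D^2v|\leq\delta$ and a uniform $C^{2,1/2}$ bound on the cylinder of radius $1/2$.

\begin{proof}[Proof of Theorem \ref{D}(4) and of Theorem \ref{B}]
\emph{Step 1: the local equation.} Near a point stratum, write
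\[
\omega=dd^cp,\qquad|x|=h-\sum\log|z_i|^2,\qquad\mu=n!\,e^{\ell}\prod\frac{\sqrt{-1}dz_i\wedge d\bar z_i}{|z_i|^2}.
\]
Here $p$ and $h$ are smooth, $dd^ch=\theta$, and $\ell$ is pluriharmonic. On the corresponding cone, $\lambda=(2\pi)^nn!\,e^{\ell(0)}dy$. Put
\[
U_j(w,s)=\big(u_j(s)+p/T-\gamma_jsh+s\ell\big)\circ\pi_T-\gamma_jTs|y| .
\]
Then $dd^cU_j=T^{-1}\pi_T^*\omega_{\gamma_j}(Ts)$, and \eqref{rescaled} reads
\begin{equation}\label{local}
\partial_sU_j=\log\det\big(\partial_{w_i}\partial_{\bar w_l}U_j\big).
\end{equation}
Write $F=F_b$. The functions $U_j$ converge in $L^1_{loc}$ to $U=F+s(\ell(0)-b|y|)$.

\emph{Step 2: generic points.} The function $F-ns\log s$ is convex in $y$ and concave in $s$. So its partial gradients, with the sign reversed in the $s$ component, form a monotone operator. By Mignot's theorem \cite{Mig}, this operator is differentiable almost everywhere. Integrating along rays, we see that $F$ has a second order Taylor polynomial $P$ in $(y,s)$ at almost every point.

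Since $\partial_sU_j$ is locally bounded, \eqref{local} gives a local bound $\det(\partial\bar\partial U_j)\geq c>0$. Hence $\tr(H'\partial\bar\partial U_j)\geq nc^{1/n}$ for every positive symmetric matrix $H'$ of determinant one. These linear inequalities pass to the distributional limit. So $H=D_y^2P$ is positive definite at almost every point. Fix a point $(y_0,s_0)$ where $P$ exists and $H>0$.

\emph{Step 3: uniform closeness.} Fix a small $\eta>0$. For all small $r$, we have $|F-P|\leq\eta r^2$ on $B_r\times[s_0-r,s_0+r]$. Choose an integer $m$ with $m\alpha$ integral and $\eta^{-1/4}\leq mr\leq2\eta^{-1/4}$. Choose times $s_-<s_0<s_+$ such that
\[
mbs_\pm\in\mathbb Z,\qquad1/m\leq|s_\pm-s_0|\leq C_b/m ,
\]
where $C_b=1+1/b$ if $b>0$ and $C_b=1$ if $b=0$. For small $\eta$, and then small $r$, we have $r^2\leq|s_\pm-s_0|\leq r$.

The forms $m(\omega-bs_\pm\theta)$ are curvature forms of Hermitian line bundles. By Proposition \ref{peak} at the times $s_\pm$,
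\[
u_j(s_\pm)\geq P(\Log_j,s_\pm)-C\eta^{1/2}r^2-o(1)\quad\text{on }M_j(B_{r/16}).
\]
We have $\partial_s^2(u_j-P)\leq C$ and $(s_+-s_-)^2\leq C\eta^{1/2}r^2$. So the same bound holds for all $s\in[s_-,s_+]$, with a larger $C$ independent of $\eta$ and $r$. The matching upper bound follows from $u_j(s)\preceq F(\cdot,s)$, which is locally uniform in $s$.

Let $P_0$ be the Taylor polynomial of $U$ at $(y_0,s_0)$ of parabolic degree two. It is quadratic in $y$ with Hessian $H$, and $\partial_sP_0$ is constant. Put $w_0=y_0/2$. The omitted terms of the second order expansion are $O(r^3)$ on parabolic cylinders of radius $r$, and $\eta$ is arbitrary. Hence
\begin{equation}\label{flat}
\limsup_j\ \sup_{|w-w_0|\leq r,\ |s-s_0|\leq r^2}|U_j-P_0|=o(r^2)\qquad(r\to0).
\end{equation}

\emph{Step 4: regularity.} We claim that $\partial_sP_0=\log\det H$. Suppose that $\partial_sP_0<\log\det H$. Then $P_0-\ve|w-w_0|^2+\ve(s-s_0)$ is a strict subsolution of \eqref{local} for small $\ve$. On the parabolic boundary of $\{|w-w_0|\leq r,\ s_0-r^2\leq s\leq s_0\}$ it is at most $P_0-\ve r^2$. By \eqref{flat} it is at most $U_j-\ve r^2/2$ there, for small $r$ and large $j$. The maximum principle gives the same inequality at $(w_0,s_0)$, which contradicts \eqref{flat}. The opposite case is excluded by reversing the signs.

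Thus the functions
\[
r^{-2}(U_j-P_0)\big(w_0+rw,\ s_0+r^2(s+1/8)\big)
\]
solve $\partial_sv=\log\det(H+\partial\bar\partial v)-\log\det H$ on the unit parabolic cylinder. To define this operator on all matrices, set $\log\det=-\infty$ off the positive cone and take the maximum with a very negative constant. This does not change the equation for our solutions, because $\partial_sU_j$ is bounded.

By \eqref{flat}, Wang's theorem applies for some fixed $r$ and all large $j$. The radius $r$ can be chosen independently of the sequence, since the bounds in Step 3 depend only on $F$ and $n$. We obtain uniform $C^{2,1/2}$ bounds and uniform parabolicity near $(w_0,s_0)$. Schauder theory gives bounds on all derivatives. Hence $U_j\to U$ smoothly near $(w_0,s_0)$. By periodicity this holds on the whole tube over a neighborhood of $(y_0,s_0)$. Passing to the limit in \eqref{local} gives $D_y^2F>0$ and the equation in Theorem \ref{D}(4) there.

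Let $\mathcal R_b$ be the set of points having a neighborhood over which this smooth convergence holds for every sequence. It is open, and we have shown that it has full measure. This proves Theorem \ref{D}(4).

\emph{Step 5: the soliton.} Replacing $T_j$ by $cT_j$ shows that $\mathcal R_0$ is invariant under $(y,s)\mapsto(cy,cs)$. So $\Sigma_{reg}=\{y:(y,1)\in\mathcal R_0\}$ is open and has full measure in $\Sigma$. Taking $s=1$ gives \eqref{soliton} and the convergence to $\omega_\infty$. Finally, by \eqref{soliton},
\[
\Ric(\omega_\infty)=-dd^c(f-y\cdot\nabla f)=-\omega_\infty+dd^c(\xi f)=-\omega_\infty+\mathcal L_\xi\omega_\infty .
\]
This proves Theorem \ref{B}.
\end{proof}

\end{document}
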